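\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Ker{\operatorname{Ker}}
\def\im{\operatorname{Im}}
\def\Kh{\operatorname{Kh}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frqq}{\mathfrak{q}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\fru}{\mathfrak{u}}
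\newcommand{\caA}{\mathcal{A}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\caU}{\mathcal{U}}
\newcommand{\Lk}{\mathsf{L}}

\begin{document}

\title[Lie algebra cohomology and Khovanov homology]{Lie algebra cohomology of irreducible Harish-Chandra modules, Dirac operators and Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kostant's theorem on $\fru$-cohomology to all irreducible Harish-Chandra modules with regular infinitesimal character and all $\theta$-stable parabolic subalgebras $\frl\oplus\fru$. The cohomology is semisimple, nothing cancels in its Euler characteristic, and Kazhdan--Lusztig--Vogan polynomials determine it in each degree. For compact $\frl$ it equals the Dirac cohomology, and unitary modules admit a Hodge decomposition, with no hermitian assumption on the group. At singular infinitesimal character we show that the problem contains knot theory: the Khovanov homology of every link is a weight space of the Lie algebra cohomology of an irreducible unitary representation of some $SL(2n,\C)$.
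\end{abstract}

\maketitle

\section{Introduction}

In 1961 Kostant \cite{K1} computed the cohomology of an irreducible finite-dimensional representation with respect to the nilradical $\fru$ of a parabolic subalgebra $\frqq=\frl\oplus\fru$. His answer is a semisimple $\frl$-module. Nothing cancels in its Euler characteristic, so all of it is visible in the character formula. Up to a $\rho$-shift it depends on $\frl$ only. Much later he accounted for the last property by means of the cubic Dirac operator \cite{K2}, whose definition does not involve $\fru$.

For an infinite-dimensional irreducible Harish-Chandra module much less has been known. The cohomology splits into pieces indexed by Weyl chambers. Vogan's work on the Kazhdan--Lusztig conjecture \cite{V1}, \cite{V2}, \cite{LV} describes the piece in the antidominant chamber. The other pieces have been found for special families: discrete series \cite{S} and their limits \cite{So}, highest weight modules of hermitian groups \cite{C}, \cite{E}, and the oscillator representation \cite{A}.

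Dirac cohomology was introduced by Vogan, following Parthasarathy \cite{P}; see \cite{HP}. Huang, Pand\v zi\'c and Renard \cite{HPR} wrote the cubic Dirac operator as $D=d+\delta$, where $d$ computes $\bar\fru$-cohomology and $\delta$ computes $\fru$-homology. They showed that the three operators have the same cohomology for unitary modules of hermitian groups, when $\frl\subset\frk$ and $\fru\supset\frp^+$. They observed the same equality for all discrete series, and suggested that a more general theorem should exist \cite[Remark 6.4]{HPR}. Huang and Xiao \cite{HX} treated simple highest weight modules.

In this paper we solve the problem for regular infinitesimal character, and we exhibit what stands in the way when it is singular. Let $G$ be a connected linear reductive Lie group with complexified Cartan decomposition $\frg=\frk\oplus\frp$ and maximal compact subgroup $K$. Let $\frqq=\frl\oplus\fru$ be any $\theta$-stable parabolic subalgebra. The Levi subgroup $L$ need not be compact.

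Suppose that $V$ is an irreducible $(\frg,K)$-module with regular infinitesimal character. It need not be unitary, and the infinitesimal character need not be integral or real. We prove that each $H^j(\fru,V)$ is a semisimple $(\frl,L\cap K)$-module (Theorem \ref{semisimple}). Even and odd degrees have no constituent in common, and up to a $\rho$-shift the total cohomology depends on $\frl$ only (Theorem \ref{total}). The multiplicities in every degree and every chamber are computed from Kazhdan--Lusztig--Vogan polynomials (Theorem \ref{degrees}). If $L$ is compact, then Dirac cohomology, $\bar\fru$-cohomology and $\fru$-homology agree (Theorem \ref{dirac}). If moreover $V$ is unitary, they have a common space of representatives (Theorem \ref{hodge}).

For the singular case, let $V_n$ be the Harish-Chandra module of $SL(2n,\C)$ unitarily induced from the trivial character of the parabolic subgroup with blocks $(n,n)$. It is irreducible and unitary. Let $\frn$ be the nilradical of a $\theta$-stable Borel subalgebra. The possible weights of $H^\cdot(\frn,V_n)$ are indexed by pairs $a,b$ of rearrangements of $(n,n,\dots,2,2,1,1)$. Mark $2n$ points on a line. Join $i$ to $j$ above the line if $a_i=a_j$, and below it if $b_i=b_j$. Let arcs with larger labels pass over arcs with smaller labels. The result is a link $\Lk(a,b)$, and we prove (Theorem \ref{khovanov}) that
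\[
H^{j}(\frn,V_n)_{(a,-b)-\rho(\frn)}\;\cong\;\Kh^{j-j_0}(\Lk(a,b);\C).
\]
The left side is a generalized weight space, the right side is Khovanov homology, and $j_0$ is an explicit shift. Every link is of the form $\Lk(a,b)$. So a version of Kostant's theorem for all unitary representations would have to compute the Khovanov homology of all links. Each of the three properties of Kostant's answer fails for the family $V_n$.

Our methods have the following sources. In the regular case we identify $\fru$-cohomology with hyperbolic localization on the flag variety. Braden \cite{Br} proved that this operation preserves purity, and Billey and Braden \cite{BiB} applied it to Schubert varieties. The corresponding positivity theorems for Hecke algebras are due to Dyer and Lehrer \cite{DL} and to Grojnowski and Haiman \cite{GH}. Since we allow arbitrary complex twists, we derive the form of Braden's theorem that we need from Mochizuki's decomposition theorem \cite{M}. The relation between category $\caO$ and Khovanov homology goes back to Bernstein, Frenkel and Khovanov \cite{BFK}, and was established by Stroppel \cite{St1}, \cite{St2} and by Brundan and Stroppel \cite{BS}. We use their results. The new point is that the whole Khovanov complex, for all links $\Lk(a,b)$ at once, is produced by the standard cochain complex of one unitary representation.

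The paper is arranged as follows. Section 2 translates $\fru$-cohomology into geometry, Section 3 proves semisimplicity, and Section 4 finds the multiplicities. Section 5 is about Dirac cohomology and the Hodge decomposition. Section 6 collects facts on wall crossing, which are applied to links in Section 7.

\section{$\fru$-cohomology and the flag variety}

Let $G$ be the identity component of a real form of a connected complex reductive group $G_\C$. The parabolic $\frqq$ is defined by a circle in $K$, with complexification $\gamma:\C^*\to K_\C$. Thus $\frl$ is the zero weight space of $\gamma$, and $\fru$ is the sum of the positive weight spaces. The centralizer $L$ of the circle is again a connected linear reductive group. We write $Q=L_\C U$ for the parabolic subgroup of $G_\C$. Until the end of Section 5, $V$ is an irreducible $(\frg,K)$-module with regular infinitesimal character.

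Let $X$ be the flag variety of $\frg$. For $x\in X$ let $\frb_x$ be the Borel subalgebra and $\frn_x$ its nilradical. On the abstract Cartan algebra $\frh=\frb_x/\frn_x$, the roots in $\frn_x$ are the positive ones. We represent the infinitesimal character of $V$ by an antidominant $\lambda\in\frh^*$; this means that no $\langle\lambda,\alpha^\vee\rangle$ with $\alpha>0$ is a positive integer. The derived functors $f_+$ and $f^!$ on $\caD$-modules are normalized to correspond to $f_*$ and $f^!$ on sheaves.

We use the following results of Beilinson and Bernstein \cite{BB1}, \cite{BB2}; see also \cite[\S\S2--3]{HMSW}. For $\mu\in W\lambda$, let $\Delta_\mu V$ be the derived localization of $V$, a complex of $\caD_\mu$-modules. It is computed by the standard complex for the homology of $V$ with respect to the bundle of Lie algebras $\frn_x$, localized at the weight $\mu+\rho$ of $\frh$. For regular antidominant $\mu$, localization is an exact equivalence, inverse to $\Gamma$. Hence $\caM=\Delta_\lambda V$ is a simple $K_\C$-equivariant $\caD_\lambda$-module; it is regular holonomic. Finally, let $\pi_1,\pi_2$ be the projections to $X$ from the variety of pairs in relative position $w$. Then
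\begin{equation}\label{intertwine}
\Delta_{w\lambda}V\cong \pi_{1+}\pi_2^!\caM[-\ell(w)]
\end{equation}
up to a twist by a $G_\C$-equivariant line bundle.

Let $X_L\subset X$ be the set of Borel subalgebras contained in $\frqq$. It is the flag variety of $\frl$. Fix a Borel subgroup $B\subset Q$ and a maximal torus in $B\cap L_\C$. Let $W^1$ be the set of shortest representatives of $W_L\backslash W$. The $Q$-orbits on $X$ are $S_w=QwB/B$, $w\in W^1$. Since $Q\cap wBw^{-1}=B\cap wBw^{-1}$, there is a map
\[
p_w:S_w\to X_L,\qquad qwB\mapsto qB.
\]
Its fibers are the $U$-orbits in $S_w$. The fixed points of $\gamma$ in $S_w$ form the variety $Z_w=L_\C wB/B$, which $p_w$ maps isomorphically onto $X_L$. The fiber through $z\in Z_w$ consists of the points attracted to $z$ by $\gamma(t)$ as $t\to0$. With $i_w:S_w\to X$ the inclusion, we put
\[
\Phi_w(\caM)=p_{w+}\,i_w^!\caM .
\]
This is a $(K_\C\cap L_\C)$-equivariant complex of twisted $\caD$-modules on $X_L$, with holonomic cohomology.

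By the Casselman--Osborne theorem \cite{CO} and regularity,
\[
H^j(\fru,V)=\bigoplus_{w\in W^1}H^j(\fru,V)_w,
\]
where the summand indexed by $w$ has infinitesimal character $w\lambda-\rho(\fru)$. This weight is regular and antidominant for $\frl$.

\begin{prop}\label{geom}
Up to a twist by an $L_\C$-equivariant line bundle, the localization of $H^j(\fru,V)_w$ on $X_L$ is $\caH^{j-\ell(w)}\Phi_w(\caM)$.
\end{prop}

\begin{proof}
Let $k:X_L\to X$ be the inclusion; its codimension is $r=\dim\fru$. For $x\in X_L$, the ideal $\fru$ of $\frn_x$ has quotient $\frn_x\cap\frl$. We restrict the standard complex to $X_L$ and apply the Hochschild--Serre spectral sequence. It starts from the derived localizations on $X_L$ of the modules $H_i(\fru,V)$, and converges to the cohomology of $Lk^*\Delta_{w\lambda}V$. Because $w\lambda$ is regular and antidominant for $\frl$, localization is exact on the summand indexed by $w$. It kills the other summands. So $\caH^{-i}(Lk^*\Delta_{w\lambda}V)$ is the localization of the $w$-summand of $H_i(\fru,V)$.

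Now $Lk^*=k^![r]$ and $H_i(\fru,V)=H^{r-i}(\fru,V)\otimes\bigwedge^r\fru$. Hence $H^j(\fru,V)_w$ localizes to $\caH^j(k^!\Delta_{w\lambda}V)$, up to a twist. The variety $\pi_1^{-1}(X_L)$ is $Q/(B\cap wBw^{-1})$. The map $\pi_2$ identifies it with $S_w$, and then $\pi_1$ becomes $p_w$. The claim follows from \eqref{intertwine} and base change.
\end{proof}

\section{Semisimplicity}

Mochizuki \cite{M} proved that the direct image of a semisimple algebraic holonomic $\caD$-module under a projective morphism of smooth varieties is a direct sum of shifts of simple modules, and that it satisfies the relative hard Lefschetz theorem. As usual, the same then holds in equivariant derived categories \cite{BL}. We deduce from this a version of Braden's theorem \cite{Br} that needs neither weights nor regular singularities.

\begin{lemma}\label{hyp}
Let $\C^*$ act with positive weights on a vector space $A^+$, with negative weights on a vector space $A^-$, and trivially on an affine space $A^0$. Let $i$ be the inclusion of $A^+\times A^0$ into $A^+\times A^-\times A^0$, and let $p:A^+\times A^0\to A^0$ be the projection. Let $\caN$ be a simple holonomic equivariant $\caD$-module on $A^+\times A^-\times A^0$. Then, in the equivariant derived category of $A^0$, the complex $p_+i^!\caN$ is a direct sum of shifts of simple modules.
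\end{lemma}

\begin{proof}
Apply the Fourier transform in the variables of $A^+$. It preserves simple holonomic modules. It also preserves equivariance, since it changes the generating vector field by an integer only. Up to a shift, it turns direct image along $A^+$ into $!$-restriction to the origin of $(A^+)^*$. All weights of $A=(A^+)^*\oplus A^-$ have the same sign. After inverting the action we may take them to be $m_1,\dots,m_r>0$. It remains to prove the assertion for $k^!\caN$, where $\caN$ is simple and equivariant on $A\times A^0$ and $k$ is the zero section. This is clear if $\caN$ is supported on the zero section, so assume that it is not.

Let $f:\C^r\times A^0\to A\times A^0$ raise the $i$-th coordinate to the power $m_i$. This finite surjective map is equivariant for the scaling action on $\C^r$. Over a dense open part of the support of $\caN$, the reduced preimage is an unramified covering. So $\caH^0f^!\caN\ne0$. Choose a simple submodule $\caN'$ of it. By adjunction there is a nonzero map $f_+\caN'\to\caN$, and by the decomposition theorem $\caN$ is a summand of $f_+\caN'$. By base change, $k^!\caN$ is a summand of $k^!\caN'$. Hence we may assume that all $m_i=1$.

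Away from the zero section, $\caN$ is now the pullback of a simple module $\caN_0$ on $\bbP^{r-1}\times A^0$. Pull $\caN_0$ back to the blowup of the zero section, which is a line bundle over $\bbP^{r-1}\times A^0$. The result is simple, and by the decomposition theorem its direct image on $A\times A^0$ has $\caN$ as a summand. By base change, $k^!\caN$ is, up to a shift, a summand of the direct image of $\caN_0$ under $\bbP^{r-1}\times A^0\to A^0$. A last application of the decomposition theorem finishes the proof.
\end{proof}

Let $z\in Z_w$. Choose a maximal torus $C$ of $L_\C$ fixing $z$, and let $\bar N$ be the $C$-stable maximal unipotent subgroup opposite to $\frb_z$. Write
\[
\bar N=(\bar N\cap U)(\bar N\cap\bar U)(\bar N\cap L_\C).
\]
Exponential coordinates identify the open cell $\Omega=\bar Nz$, equivariantly for $C$, with a space $A^+\times A^-\times A^0$ as in Lemma \ref{hyp}. Here $A^0=Z_w\cap\Omega$, which we regard as an open subset of $X_L$. A point attracted to $A^0$ must lie in the invariant open set $\Omega$. Therefore $p_w^{-1}(A^0)=A^+\times A^0$, and $p_w$ is the projection.

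The action of $\bar N$ trivializes $\caD_\lambda$ on $\Omega$. In this trivialization $d\gamma(1)\in\frg$ acts as its vector field plus a constant $c$. It acts on the cohomology sheaves of $\Phi_w(\caM)$ by the scalar $c$. These sheaves are equivariant for $\gamma$, so they vanish unless $c\in\bbZ$. If $c\in\bbZ$, then $\caM|_\Omega$ is an equivariant $\caD$-module in the ordinary sense, and it is simple or zero. Lemma \ref{hyp} gives:

\begin{prop}\label{split}
Zariski locally on $X_L$, the complex $\Phi_w(\caM)$ is $\C^*$-equivariantly a direct sum of shifts of simple modules. \qed
\end{prop}

\begin{thm}\label{semisimple}
Each $H^j(\fru,V)$ is a semisimple $(\frl,L\cap K)$-module of finite length.
\end{thm}

\begin{proof}
By Proposition \ref{split}, the cohomology sheaves of $\Phi_w(\caM)$ are holonomic and locally semisimple. The decomposition of a semisimple holonomic module according to the supports of its simple summands is canonical, so the local decompositions glue. Each piece is then the intermediate extension of its restriction to any dense open part of its support. On a small such part it is semisimple, so it is semisimple everywhere. Now apply Proposition \ref{geom} and the localization equivalence for $\frl$, and recall that $L\cap K$ is connected.
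\end{proof}

\section{Multiplicities and degrees}

For an irreducible $(\frl,L\cap K)$-module $E$, put
\[
m_E(t)=\sum_j\,[H^j(\fru,V):E]\;t^j .
\]
We will find these polynomials by looking at fibers. For a complex $\caN$ of twisted $\caD$-modules and a point $x$, let $\caN_x$ denote the cohomology of the $!$-restriction of $\caN$ to $x$.

Let $C$ be a $\theta$-stable maximal torus of $L_\C$, with Lie algebra $\frc$, and let $T=C\cap K_\C$. Let $\nu\in\frc^*$ represent the infinitesimal character of $V$. There is a unique $z\in X$ such that $\frb_z$ contains $\frc$ and identifies $\nu$ with $\lambda$. By a \emph{parameter} we mean these data together with a one-dimensional $(\frc,T)$-module $\Lambda$ of weight $\nu-\rho(\frn_z)$. This notion involves $\frl$ but not $\fru$. We set
\[
P_G(\Lambda,V;t)=\sum_j\dim\Hom_{\frc,T}\bigl(\Lambda,H^j(\frn_z,V)\bigr)\,t^j .
\]
The weight $\nu$ is antidominant for $\frn_z$. Hence the following theorem of Lusztig and Vogan applies (\cite{LV}, \cite{V2}; see also \cite[Chapters 16, 17]{ABV}).

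\begin{quote}
(KLV) The polynomial $P_G(\Lambda,V;t)$ contains only even or only odd powers of $t$. Up to normalization, it is a Kazhdan--Lusztig--Vogan polynomial.
\end{quote}

The point $z$ lies in some $Z_w$. Put $x=p_w(z)$, so that $\frn_x=(\frn_z\cap\frl)\oplus\fru$. Put
\[
\Lambda'=\Lambda\otimes\C_{\rho(\frn_z)-\rho(\frn_x)},
\]
and define $P_L(\Lambda',E;t)$ as above, using $H^j(\frn_z\cap\frl,E)$.

These polynomials for $L$ are triangular in the following sense. Let $E$ have infinitesimal character $w\lambda-\rho(\fru)$. Its localization is the intermediate extension of a line bundle on a $(K_\C\cap L_\C)$-orbit. A point $x$ of this orbit, a $\theta$-stable maximal torus fixing $x$, and the fiber of the line bundle give a parameter $\Lambda_E$. Then $P_L(\Lambda_E',E;t)$ is a power of $t$. For $E_1\not\cong E$, we have $P_L(\Lambda_E',E_1;t)=0$ unless $E_1$ has the same infinitesimal character and strictly larger support.

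The group $T$ acts on the fibers $\caM_z$ and $\Phi_w(\caM)_x$. The twists by line bundles in Section 2 change these actions by algebraic characters of the connected group $C$, and such characters are determined by their differentials. So there is no ambiguity in speaking of the $\Lambda$-parts of the fibers. By the description of localization in Section 2 and by Propositions \ref{geom} and \ref{split}, the Poincar\'e polynomials of the two $\Lambda$-parts are
\begin{equation}\label{fibers}
P_G(\Lambda,V;t)\qquad\text{and}\qquad t^{-\ell(w)}\sum_E m_E(t)\,P_L(\Lambda',E;t).
\end{equation}

\begin{prop}\label{pm}
The two expressions in \eqref{fibers} agree at $t=1$ and at $t=-1$. If $w=1$, they agree identically.
\end{prop}

\begin{proof}
Let $A^+$ be the fiber of $p_w$ over $x$, and let $\caN$ be the $!$-restriction of $\caM$ to $A^+$. By base change, $\Phi_w(\caM)_x=H^\cdot(A^+,\caN)$, while $\caM_z=H^\cdot_{\{z\}}(A^+,\caN)$. If $w=1$, then $A^+=\{z\}$ and we are done.

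In general, use the trivialization on $\Omega$ from Section 3, and twist the action of $T$ by the character determined by $\Lambda$. Then $\caN$ becomes a $T$-equivariant constructible complex, and the $\Lambda$-parts are the invariants of $\pi_0(T)$. The subgroup $\gamma(\C^*)$ of $T$ acts on $A^+\setminus\{z\}$ with finite stabilizers, so the equivariant cohomology of this set is bounded. Therefore
\[
H^j_{\C^*,\{z\}}(A^+,\caN)\longrightarrow H^j_{\C^*}(A^+,\caN)
\]
is an isomorphism for large $j$. It commutes with $\pi_0(T)$.

The $\Lambda$-part of the source is free over $H^\cdot_{\C^*}(\mathrm{pt})$, because by (KLV) the ordinary cohomology lies in degrees of one parity. The target is free by Proposition \ref{split}. For a free module, the dimension in a large degree $j$ is the total dimension of the ordinary cohomology in the degrees congruent to $j$ modulo $2$. So the even parts of the two fibers have equal dimension, and so do the odd parts.
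\end{proof}

\begin{thm}\label{total}
Let $V$ be an irreducible $(\frg,K)$-module with regular infinitesimal character, and let $\frqq=\frl\oplus\fru$ be a $\theta$-stable parabolic subalgebra.

(a) No irreducible module occurs in $H^\cdot(\fru,V)$ in both an even and an odd degree.

(b) The total multiplicities are the unique solution of the triangular system
\[
\sum_E m_E(1)\,P_L(\Lambda',E;1)=P_G(\Lambda,V;1),
\]
where $\Lambda$ runs over all parameters.

(c) If $\frl\oplus\fru_1$ is another $\theta$-stable parabolic subalgebra with Levi factor $\frl$, then
\[
H^\cdot(\fru_1,V)\cong H^\cdot(\fru,V)\otimes\C_{\rho(\fru)-\rho(\fru_1)}
\]
as ungraded $(\frl,L\cap K)$-modules.
\end{thm}

\begin{proof}
Part (b) is Proposition \ref{pm} at $t=1$. By the same proposition and (KLV), the values of $\sum_Em_E(t)P_L(\Lambda',E;t)$ at $1$ and $-1$ have the same absolute value. All coefficients are nonnegative, so only one parity of exponents appears. Taking $\Lambda=\Lambda_E$ gives (a). Replacing $\fru$ by $\fru_1$ changes the system in (b) only by twisting each $\Lambda'$ with the character $\rho(\fru)-\rho(\fru_1)$ of $L_\C$. Together with Theorem \ref{semisimple}, this proves (c).
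\end{proof}

The next statement should be compared with \cite[Remark 7.7]{HPR}.

\begin{cor}
Let $\frl_1\oplus\fru_1\subset\frl\oplus\fru$ be $\theta$-stable parabolic subalgebras. The Hochschild--Serre spectral sequence
\[
H^i\bigl(\fru_1\cap\frl,H^j(\fru,V)\bigr)\Longrightarrow H^{i+j}(\fru_1,V)
\]
degenerates.
\end{cor}

\begin{proof}
Apply Theorem \ref{total}(b) to each irreducible summand of $H^\cdot(\fru,V)$, with $L$ in place of $G$. Then apply it to $V$. This shows that the multiplicities in the $E_2$-term solve the same triangular system as those in $H^\cdot(\fru_1,V)$. The two modules therefore have the same length.
\end{proof}

We now turn to the individual degrees. Put
\[
\chi_w(V)=\sum_j\,[H^j(\fru,V)_w]\;t^j,
\]
a polynomial with coefficients in the Grothendieck group of $L$. We extend $\chi_w$ additively to semisimple modules $V$. The last assertion of Proposition \ref{pm} is a triangular system that determines $\chi_1(V)$. Any other element of $W^1$ has the form $ws$, with $w\in W^1$, $s$ a simple reflection, and $\ell(ws)=\ell(w)+1$. If $s$ is not integral for $\lambda$, then $s\lambda$ is again antidominant. In that case we replace $(\lambda,ws)$ by $(s\lambda,w)$, which describes the same summand of the cohomology.

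Suppose that $s$ is integral. Let $\pi:X\to X_s$ be the corresponding $\bbP^1$-fibration. After a twist by a line bundle, $\caD_\lambda$ comes from $X_s$, so $\pi^!\pi_+\caM$ is defined. If $\caM$ is a pullback from $X_s$, we write $s\in\tau(V)$; then $\pi^!\pi_+\caM=\caM[2]\oplus\caM$. Otherwise $\pi_+\caM$ lies in degree $0$, and by the decomposition theorem $\pi^!\pi_+\caM=\caU[1]$ with $\caU$ semisimple. The module $U_s(V)=\Gamma(X,\caU)$ is the one studied by Vogan, and its decomposition is read off from the Kazhdan--Lusztig--Vogan polynomials \cite{V1}, \cite{V2}. Let $\psi$ be the translation equivalence for $L$ from infinitesimal character $w\lambda-\rho(\fru)$ to $ws\lambda-\rho(\fru)$.

\begin{thm}\label{degrees}
With this notation,
\[
\chi_{ws}(V)=
\begin{cases}
t^{-1}\,\psi\chi_w(V)&\text{if } s\in\tau(V),\\
\psi\chi_w(U_s(V))-t\,\psi\chi_w(V)&\text{otherwise.}
\end{cases}
\]
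Consequently, by induction on length, the Kazhdan--Lusztig--Vogan polynomials of $G$ and $L$ determine $H^j(\fru,V)$ for every $j$.
\end{thm}

\begin{proof}
The map $\pi$ is an isomorphism from $S_w$ onto its image, and $\pi^{-1}\pi(S_w)$ is the union of the closed subset $S_w$ and the open subset $S_{ws}$. The maps $p_w$ and $p_{ws}$ are restrictions of a single map from this union to $X_L$. By base change we get a distinguished triangle
\[
\Phi_w(\caM)\longrightarrow\Phi_w(\pi^!\pi_+\caM)\longrightarrow\Phi_{ws}(\caM).
\]
Consider the long exact sequence of $\C^*$-equivariant cohomology of the $\Lambda$-parts of the fibers at $x$. By Proposition \ref{split}, its three terms are free over $H^\cdot_{\C^*}(\mathrm{pt})$.

The fiber of $S_w\cup S_{ws}$ over $x$ has two fixed points, one in $S_w$ and one in $S_{ws}$. As in Proposition \ref{pm}, in large degrees the middle term is the direct sum of their contributions, and the first arrow is the inclusion of one of them. By freeness, the first arrow is injective in all degrees. So we have a short exact sequence of free modules, and the ordinary Poincar\'e polynomials are additive. By \eqref{fibers} and triangularity, the graded multiplicities of simple modules are additive too. Inserting the two formulas for $\pi^!\pi_+\caM$ and the shifts from Proposition \ref{geom} gives the result.
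\end{proof}

Long exact sequences relating these three cohomologies go back to \cite{V1}. The theorem says that their connecting maps vanish in every chamber.

\begin{example}
Let $\frt\subset\frk$ be a Cartan subalgebra of $\frg$, and let $\frt\oplus\frn$ be an arbitrary Borel subalgebra. Let $V$ be a Vogan--Zuckerman module attached to $\frqq_1=\frl_1\oplus\fru_1\supset\frt$. Assume that its infinitesimal character $\xi\in\frt^*$ is regular, integral, and dominant for a Borel subalgebra in $\frqq_1$. Then $\caM$ is the direct image of a line bundle on the smooth closed subvariety $Y$ of Borel subalgebras contained in a $K_\C$-conjugate of $\bar\frqq_1$ (see \cite{Ki}).

The fixed points in $Y$ correspond to the weights $\mu=\sigma v\xi$, with $\sigma\in W_K$ and $v\in W_{L_1}$. Put $\Psi=\Delta(\frk)\cup\sigma\Delta(\frl_1)$. The tangent weights of $Y$ at this point are the $\alpha\in\Psi$ with $\langle\mu,\alpha\rangle>0$. Suppose that $d^+$ of them lie in $\Delta(\frn)$ and $d^-$ do not. Then $\Phi_w(\caM)$ is one-dimensional, in degree $d^--d^+$. Hence each weight $\mu-\rho(\frn)$ occurs exactly once in $H^\cdot(\frn,V)$, in degree
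\[
\#\{\alpha\in\Delta(\frn)\cap\Psi:\langle\mu,\alpha\rangle<0\}
+\#\{\alpha\in\Delta(\frn)\setminus\Psi:\langle\mu,\alpha\rangle>0\},
\]
and no other weight occurs. For $\frl_1=\frg$ this is Kostant's formula, and for $\frl_1=\frt$ it is Schmid's. The Dirac cohomology of these modules was found in \cite{HKP}.
\end{example}

\section{Hodge decomposition for a compact Levi subalgebra}

In this section $G$ is semisimple and $\frl\subset\frk$. We recall the setting of \cite[\S\S2--3]{HPR}. The spin module is $S=\bigwedge^\cdot\fru\otimes\C_{\rho(\bar\fru)}$, and a double cover $\tilde L$ of $L$ acts on $V\otimes S$. The cubic Dirac operator acts as $D=d+\delta$. Here $d$ is the differential of $\bar\fru$-cohomology, of degree $1$, and $\delta$ is a nonzero multiple of the differential of $\fru$-homology, of degree $-1$. Both commute with $\tilde L$. The operator $D^2=d\delta+\delta d$ is a scalar on each $\tilde L$-isotypic component. The Dirac cohomology is
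\[
H_D(\frg,\frl;V)=\Ker D/(\Ker D\cap\im D).
\]

\begin{thm}\label{dirac}
For every irreducible $(\frg,K)$-module $V$ with regular infinitesimal character, there are isomorphisms of $\tilde L$-modules
\[
H_D(\frg,\frl;V)\cong H^\cdot(\bar\fru,V)\otimes\C_{\rho(\bar\fru)}\cong H_\cdot(\fru,V)\otimes\C_{\rho(\bar\fru)}.
\]
Each $\tilde L$-type occurs in only one of the even and odd parts.
\end{thm}

\begin{proof}
Fix an $\tilde L$-type $E$ and put $C_E=\Hom_{\tilde L}(E,V\otimes S)$. If $D^2\neq0$ on $C_E$, then none of $d$, $\delta$, $D$ has cohomology there. If $D^2=0$, the degree defines a finite filtration of the $\bbZ_2$-graded complex $(C_E,D)$. The spectral sequence starts from the cohomology of $d$, and its differentials are odd. They vanish by Theorem \ref{total}(a) for $\bar\fru$. The same argument applies to $\delta$, by Poincar\'e duality and Theorem \ref{total}(a) for $\fru$.
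\end{proof}

Now assume that $V$ is also unitary, and let $\langle\,,\rangle$ be the positive definite form on $V\otimes S$ from \cite[\S4]{HPR}. Since $G$ and $K$ have equal rank, $\theta=\operatorname{Ad}(k_0)$ for some $k_0\in L$ that is central in $K$. A multiple of $k_0$ acts on $V$ as a self-adjoint involution $\theta_V$. Put
\[
(v,v')=\langle(\theta_V\otimes1)v,v'\rangle .
\]
By \cite[Corollary 4.3]{HPR}, the $\langle\,,\rangle$-adjoint of $d$ is obtained from $\delta$ by changing the sign of the terms in which $\frp$ acts on $V$. So $d$ and $\delta$ are adjoint for the form $(\,,)$. Different degrees are orthogonal for this form. It is indefinite in general, but we have the following substitute for positivity.

\begin{lemma}\label{definite}
The form $(\,,)$ induces a definite form on each $\tilde L$-isotypic component of $H_D(\frg,\frl;V)$.
\end{lemma}

\begin{proof}
Write $D=D(\frg,\frk)+D_\Delta(\frk,\frl)$ as in \cite[Theorem 5.2]{HPR}. By \cite[Corollary 5.6, Remark 4.8]{HPR}, the common kernel $\caK$ of the two summands maps isomorphically onto the Dirac cohomology. It suffices to show that $\theta_V\otimes1$ is a scalar on the $E$-isotypic part of $\caK$.

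Let $\epsilon_\frk$ and $\epsilon_\frp$ be the parity operators of $\bigwedge^\cdot(\fru\cap\frk)$ and $\bigwedge^\cdot(\fru\cap\frp)$. Three operators are scalar on this isotypic part. The first is $\theta_V\otimes\epsilon_\frp$, which is a multiple of the action of a lift of $k_0$. The second is $\epsilon_\frk\epsilon_\frp$, by Theorem \ref{dirac}. The third is $\epsilon_\frk$: by Kostant's theorem for $\frk$, the type $E$ occurs in $\Ker D_\Delta(\frk,\frl)$ for at most one $\tilde K$-type, and in one degree. Their product is $\theta_V\otimes 1$.
\end{proof}

\begin{thm}\label{hodge}
Let $V$ be irreducible and unitary, with regular infinitesimal character. There is a decomposition of graded $\tilde L$-modules
\[
V\otimes S=\caH\oplus\caA
\]
such that $d=\delta=0$ on $\caH$, the space $\caA$ is stable under $d$ and $\delta$, and none of $d$, $\delta$, $D$ has cohomology on $\caA$. Thus $\caH$ represents $\bar\fru$-cohomology, $\fru$-homology and Dirac cohomology at the same time.
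\end{thm}

\begin{proof}
It is enough to treat a space $C_E$ on which $D^2=0$. We first claim that $d$ and $\delta$ have cohomology of the same finite dimension in each degree.

The form $(\,,)$ identifies the full antilinear dual of $(C_E,\delta)$ with the complex $(C_E,d)$ formed from the direct product of the $K$-isotypic components of $V$. Passing from the direct sum to the direct product does not change the cohomology. Indeed, the Hochschild--Serre filtration for the subalgebra $\bar\fru\cap\frk$ reduces this statement to the same one for the $E$-part of $H^\cdot(\bar\fru\cap\frk,V)\otimes\bigwedge^\cdot(\fru\cap\frp)\otimes\C_{\rho(\bar\fru)}$. By Kostant's theorem, only finitely many $K$-types contribute to that space. This proves the claim.

Next, $C_E$ is a bounded graded module over the exterior algebra on $d$ and $\delta$. This algebra is self-injective, so $C_E$ is the sum of a free module and a module killed by $d\delta$. None of the three operators has cohomology on a free module. A module killed by $d\delta$ is described by the maps from its top to its radical, which form a representation of two finite quivers of type $A$. Hence it is a direct sum of zigzags. A zigzag has a basis $e_0,\dots,e_r$ in consecutive degrees, whose members are alternately sources and sinks. Sinks are killed by $d$ and $\delta$. For a source we have $de_i=e_{i+1}$ and $\delta e_i=e_{i-1}$, with $e_{-1}=e_{r+1}=0$. We must show that only $r=0$ occurs.

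If $r$ is odd, then one of $d$, $\delta$ has cohomology in both parities. This contradicts Theorem \ref{total}(a). Suppose that $r\ge2$ is even and $e_0$ is a sink. Then $e_0$ and $-e_2$ represent the same nonzero class in Dirac cohomology. So $(e_0,e_0)=-(e_0,e_2)=0$, contrary to Lemma \ref{definite}. In all remaining zigzags, $e_r$ spans the cohomology of $d$ and $e_0$ spans the cohomology of $\delta$. Comparing the sums of the degrees and using the claim, we find that the numbers $r$ add up to $0$.
\end{proof}

\begin{rmk}
Theorem \ref{dirac} fails without regularity, even for tempered modules. The totally degenerate limit of discrete series of $SU(2,1)$ has nonzero $\frn$-cohomology for a Borel subalgebra containing a compact Cartan subalgebra \cite{Ca}. Its infinitesimal character is $0$, so it has no Dirac cohomology, by \cite{HP} and \cite[Corollary 5.6]{HPR}. On the other hand, the hermitian theorem of \cite{HPR}, with $\fru\supset\frp^+$, allows singular infinitesimal character. It is therefore not a special case of ours.
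\end{rmk}

\section{Wall crossing}

Let $\frb=\frh\oplus\frn$ be a Borel subalgebra of a complex semisimple Lie algebra $\frg$. Let $Y$ be a bounded complex of $\frg$-modules with a generalized infinitesimal character. We write $H^\cdot_\nu(Y)$ for the generalized $(\nu-\rho)$-weight space in the hypercohomology $H^\cdot(\frn,Y)$.

Let $\nu$ be a regular integral weight, and let $\xi$ be an integral weight in the closure of the chamber of $\nu$. The translation functors $T_\nu^\xi$ and $T_\xi^\nu$ are exact and biadjoint. We refer to \cite[Chapter 7]{Hu} for their effect on Verma modules. The following lemma is a form of the translation principle for Lie algebra cohomology (compare \cite{V1}). We prove it because we need to know the maps.

\begin{lemma}\label{wall}
(a) If $Y$ has generalized infinitesimal character $\xi$, then $H^\cdot_\xi(Y)\cong H^\cdot_\nu(T_\xi^\nu Y)$. The isomorphism respects the nilpotent parts of the actions of $\frh$.

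(b) Suppose that $\xi$ is orthogonal to exactly one positive root $\alpha$, and that $\langle\nu,\alpha\rangle>0$. Put $\Theta=T_\xi^\nu T_\nu^\xi$. If $Y$ has generalized infinitesimal character $\nu$, then
\[
H^\cdot_{s_\alpha\nu}(Y)\cong H^\cdot_\nu(\Theta Y\to Y),\qquad
H^\cdot_\nu(Y)\cong H^\cdot_{s_\alpha\nu}(Y\to\Theta Y).
\]
Here the arrows are the adjunction morphisms, $\Theta$ is placed in degree $0$, and total complexes are understood.
\end{lemma}

\begin{proof}
For a finite-dimensional nilpotent $\frh$-module $F$, put
\[
M(\nu,F)=U(\frg)\otimes_{U(\frb)}(\C_{\nu-\rho}\otimes F).
\]
Let $F_k=S(\frh)/\frh^kS(\frh)$. The derived functor $\varinjlim R\Hom_\frh(F_k,\cdot)$ is local cohomology at the origin. On complexes with locally finite cohomology it takes the generalized zero weight space. So Shapiro's lemma and the Casselman--Osborne theorem give
\[
H^\cdot_\nu(Y)=\varinjlim_k\Ext^\cdot_\frg(M(\nu,F_k),Y).
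\]

The usual Verma filtration of the tensor product of $M(\nu,F)$ with a finite-dimensional module is natural in $F$. Hence $T_\nu^\xi M(\nu,F)\cong M(\xi,F)$ naturally in $F$, and (a) follows by adjunction.

In the situation of (b), the same filtration gives natural exact sequences
\begin{gather*}
0\to M(\nu,F)\to\Theta M(\nu,F)\to M(s_\alpha\nu,F)\to0,\\
0\to M(\nu,F)\to\Theta M(s_\alpha\nu,F)\to M(s_\alpha\nu,F)\to0.
\end{gather*}
The weight $\nu-\rho$ does not occur in $M(s_\alpha\nu,F)$. So the adjunction morphism $M(\nu,F)\to\Theta M(\nu,F)$ lands in the submodule shown in the first sequence. It is nonzero for $F=\C$. By exactness in $F$, it is an isomorphism onto that submodule for all $F$. In the same way, the surjection in the second sequence may be taken to be the adjunction morphism.

Now resolve $Y$ by injective modules that locally have the same generalized infinitesimal character. The functor $\Theta$ preserves this class of modules. Take homomorphisms from the two sequences into the resolution, move $\Theta$ to the second argument by adjunction, and pass to the limit over $k$.
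\end{proof}

From now on $G=SL(m,\C)$. We identify $\frg$ with $\frg_1\oplus\frg_1$, where $\frg_1=\mathfrak{sl}(m,\C)$, in such a way that $\frk$ is the diagonal. Let $\frn=\frn_1\oplus\frn_1$, where $\frn_1$ consists of the strictly upper triangular matrices. This is the nilradical of a $\theta$-stable Borel subalgebra. Weights of $\frg$ are pairs of weights of $\frg_1$. We now write $\rho$ for $\rho(\frn_1)$, and we put $N=\dim\frn_1$.

\begin{lemma}\label{base}
Let $Y$ be a bounded complex of $(\frg,K)$-modules of finite length, with the generalized infinitesimal character of the trivial module. There is a natural isomorphism
\[
H^j_{(\rho,-\rho)}(Y)\cong H^{j-N}(Y^K).
\]
\end{lemma}

\begin{proof}
Let $\omega$ span $\bigwedge^N(\frn/\frn\cap\frk)^*$. If $v$ is $K$-invariant, then $v\otimes\omega$ is a relative cochain of top degree for the pair $(\frn,\frn\cap\frk)$, hence a cocycle. This defines a chain map from $Y^K[-N]$ to the cochain complex of $Y$. We compose it with localization at the weight $(0,-2\rho)$. Both sides are exact in $Y$, so it suffices to show that the map is a quasi-isomorphism when $Y$ is an irreducible module.

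For the trivial module, the weight space is $H^0(\frn_1,\C)\otimes H^N(\frn_1,\C)$, and the component of $\omega$ in it is nonzero.

Any other irreducible $Y$ has $Y^K=0$, since there is only one irreducible spherical module with a given infinitesimal character. The open $K_\C$-orbit in $X$ consists of the pairs of opposite Borel subalgebras. Its stabilizer is connected, so the trivial module is the only irreducible one whose localization is nonzero on it. The weight $(\rho,-\rho)$ corresponds to $w=(w_0,1)$, and $S_w$ lies in the open orbit. By Proposition \ref{geom}, $H^\cdot_{(\rho,-\rho)}(Y)=0$.
\end{proof}

For $M,M'$ in the category $\caO$ of $\frg_1$, let $\caL(M,M')$ be the space of $\frk$-finite linear maps from $M$ to $M'$. The first copy of $\frg_1$ acts through $M'$ and the second through $M$. This is a $(\frg,K)$-module of finite length, and
\[
\caL(M,M')^K=\Hom_{\frg_1}(M,M').
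\]
If $M$ and $M'$ have generalized infinitesimal characters $\xi$ and $\xi'$, then $\caL(M,M')$ has generalized infinitesimal character $(\xi',-\xi)$. For finite-dimensional modules $E$ and $E'$,
\begin{equation}\label{tensor}
\caL(M,M')\otimes(E'\boxtimes E)=\caL(M\otimes E^*,M'\otimes E').
\end{equation}
So translation functors for the two copies of $\frg_1$ can be applied to $M'$ and to $M$, respectively. For the second copy, the adjunction morphisms change direction.

\section{Singular infinitesimal character and Khovanov homology}

Let $m=2n$, so that $N=n(2n-1)$. Let $\frqq_0\subset\frg_1$ be the standard parabolic subalgebra with blocks $(n,n)$, and let $\fru_0$ be its nilradical. Let $V_n$ be the Harish-Chandra module obtained by normalized induction from the trivial character of the corresponding subgroup of $G$. It is unitary and irreducible \cite{Ste}. We write weights of $\frg_1$ as $m$-tuples modulo constants, and put
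\[
\eta=(n,n,n-1,n-1,\dots,1,1).
\]
The infinitesimal character of $V_n$ is $(\eta,-\eta)$. Hence $H^\cdot(\frn,V_n)$ is the sum of the spaces $H^\cdot_{(a,-b)}(V_n)$, where $a$ and $b$ run over the rearrangements of $\eta$.

Mark the points $1,\dots,2n$ on a horizontal line. For each $c\in\{1,\dots,n\}$, join the two points $i$ with $a_i=c$ by an arc in the upper half-plane. Join the two points with $b_i=c$ by an arc in the lower half-plane. Give both arcs the label $c$. At each crossing, let the arc with the larger label pass over. The arcs in each half-plane then lie in different layers, so the link $\Lk(a,b)$ does not depend on how they are drawn.

Orient the link. Write $i\sim j$ if it crosses the horizontal line in the same direction at $i$ and at $j$. Put
\[
j_0=N+\#\{i<j:\ i\sim j,\ a_i<a_j\}-\#\{i<j:\ i\sim j,\ b_i<b_j\}.
\]
We denote by $\Kh^r$ the Khovanov homology \cite{Kh1} with complex coefficients in homological degree $r$, summed over all quantum degrees. It is the cohomology of the cube of resolutions of a diagram. Each circle contributes a tensor factor $\C[x]/(x^2)$, the edges are saddle maps, and the oriented resolution is placed in degree $0$.

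We start by describing $V_n$ in terms of category $\caO$. Let
\[
J=U(\frg_1)\otimes_{U(\frqq_0)}\C_{-\rho(\fru_0)}.
\]
Only one rearrangement of $\eta$ is strictly decreasing on both blocks. So $J$ is the only generalized Verma module with infinitesimal character $\eta$ in the parabolic category $\caO^{\frqq_0}$. It is therefore simple, self-dual, projective and injective in that category. By self-duality, $\caL(J,J)$ is the $\frk$-finite dual of a generalized Verma module for $\frqq_0\oplus\frqq_0^{\mathrm{opp}}$. This subalgebra is the complexification of the real parabolic above, and the inducing character is the square root of the modular character. Hence
\[
V_n=\caL(J,J).
\]
Put $P=T_\eta^\rho J$. It is a projective and injective object of the principal block $\caO^{\frqq_0}_0$.

Next we recall the diagrammatic description of such objects. Let $\caT_n$ be the following additive category \cite{Kh2}. It is generated by the crossingless tangles in the upper half-plane with endpoints $1,\dots,2n$. To form $\Hom(t,t')$, glue $t'$ to the reflection of $t$, and take one tensor factor $\C[x]/(x^2)$ for each circle. Composition is given by saddle maps. The indecomposable objects are the crossingless matchings.

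Let $F_i:\caT_n\to\caT_{n-1}$ join the endpoints $i$ and $i+1$. Let $G_i:\caT_{n-1}\to\caT_n$ insert a small arc with these endpoints. Then $G_i$ is left adjoint to $F_i$, and the counit is the saddle $\sigma_i:G_iF_i\to\mathrm{Id}$. Let $\Theta_i$ be translation through the $i$-th simple wall. We use the following theorem of Stroppel \cite[Theorem 2]{St2} and Brundan and Stroppel \cite[Theorems 1.1 and 1.2]{BS}.

\begin{quote}
The category of projective-injective objects of $\caO_0^{\frqq_0}$ is equivalent to $\caT_n$, in such a way that $\Theta_i$ is isomorphic to $G_iF_i$ for each $i$.
\end{quote}

\begin{lemma}\label{match}
(a) Under this equivalence, $P$ corresponds to the matching $t_0$ with arcs $(1,2),(3,4),\dots,(2n-1,2n)$.

(b) The isomorphism $\Theta_i\cong G_iF_i$ can be chosen so that the adjunction morphism $\Theta_i\to\mathrm{Id}$ corresponds to $\sigma_i$.
\end{lemma}

\begin{proof}
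(a) For odd $i$, the weight $\eta$ lies on the $i$-th wall, so $\Theta_iP\cong P\oplus P$. Each indecomposable summand of $P$ therefore contains the arc $(i,i+1)$. Thus $P$ is a multiple of $t_0$. Since $T_\rho^\eta T_\eta^\rho J$ is the sum of $2^n$ copies of $J$, we have $\dim\End P=2^n=\dim\End t_0$.

(b) By adjunction, the morphism $\varepsilon:\Theta_i\to\mathrm{Id}$ has the form $\sigma_i\circ gF_i$ for an endomorphism $g$ of $G_i$. We show that $g$ is invertible. If it is not, then $g_t$ fails to be invertible for some matching $t$. The object $t'=G_it$ is indecomposable, so $g_t$ lies in the radical of the category. Since $F_it'\cong t\oplus t$, the morphism $\varepsilon_{t'}$ lies in the radical as well. But $\varepsilon$ is split surjective on $\Theta_it'\cong t'\oplus t'$, by the triangle identity. This is a contradiction.
\end{proof}

\begin{thm}\label{khovanov}
For all rearrangements $a,b$ of $\eta$ and all $j$,
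\[
H^j_{(a,-b)}(V_n)\cong\Kh^{j-j_0}(\Lk(a,b)).
\]
Every link is isotopic to some $\Lk(a,b)$. One can take $n$ to be its arc index and $b=\eta$.
\end{thm}

\begin{proof}
Write $a=v\eta$ and $b=w\eta$, with permutations $v,w$ of minimal length. Let $R_i$ be the complex of functors $\Theta_i\to\mathrm{Id}$, in degrees $0$ and $1$. For a reduced expression $v=s_{i_1}\cdots s_{i_k}$ put $R_v=R_{i_1}\cdots R_{i_k}$, and define $R_w$ in the same way.

By Lemma \ref{wall}(a) and \eqref{tensor},
\[
H^\cdot_{(a,-b)}(V_n)\cong H^\cdot_{(v\rho,-w\rho)}\bigl(\caL(P,P)\bigr).
\]
We remove the letters of $v$ one at a time from the right. If $v=v's_i>v'$, we use the first isomorphism of Lemma \ref{wall}(b) in the first copy of $\frg_1$, with $\nu=v'\rho$ and $\alpha=v'\alpha_i$. If $w=w's_i>w'$, we use the second isomorphism in the second copy, with $\nu=-w\rho$ and $\alpha=w'\alpha_i$. By \eqref{tensor}, each step applies $R_i$ to one of the arguments of $\caL$. At the end Lemma \ref{base} applies, and we obtain
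\begin{equation}\label{cube}
H^j_{(a,-b)}(V_n)\cong H^j_{(\rho,-\rho)}\bigl(\caL(R_wP,R_vP)\bigr)
\cong H^{j-N}\Hom_{\frg_1}^\cdot(R_wP,R_vP).
\end{equation}

By Lemma \ref{match}, $R_vP$ is the cube of resolutions of a tangle diagram. This diagram consists of the arcs of $t_0$, with the braid of the reduced word for $v$ hanging below them. At each crossing the $0$-resolution is the one containing a cup and a cap. This says that the strand which starts further to the left at the top passes over. The $k$-th strand from the left at the top ends at $v(k)$, and $a_{v(k)}=\eta_k$. By minimality of $v$, the two strands of one arc do not cross. So this tangle is the upper half of $\Lk(a,b)$. In the same way, the reflection of the tangle for $w$ is the lower half.

By the definition of morphisms in $\caT_n$, the last complex in \eqref{cube} is therefore the cube of resolutions of a diagram of $\Lk(a,b)$. Its edge signs make all faces anticommute, and any two such choices of signs give isomorphic complexes.

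It remains to locate the oriented resolution. In the upper braid, the strands ending at $i<j$ cross exactly when $a_i<a_j$. The oriented resolution of this crossing is the identity braid if $i\sim j$, and the cup and cap otherwise. These have degrees $1$ and $0$. For the lower braid the corresponding degrees are $-1$ and $0$. So the oriented resolution lies in degree $j_0-N$, which proves the formula.

Finally, every link has an arc presentation \cite{Cr}. It then meets an axis in $n$ points, and consists of $n$ arcs in different half-planes bounded by the axis. The least such $n$ is the arc index. Rotate the half-planes, keeping their cyclic order, until all of them project to the upper half-plane. Label them $1,\dots,n$ from back to front. Replace each point on the axis by two adjacent points, joined by a small arc below the axis. The link is unchanged, and it now has the form $\Lk(a,\eta)$.
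\end{proof}

We finish by showing that the regularity assumption cannot be dropped from Theorem \ref{semisimple} or from Theorem \ref{total}(a),(c), even for unitary modules.

\begin{cor}
(a) The $\frh$-module $H^1(\frn,V_1)$ is not semisimple.

(b) For some $n$, a weight occurs in $H^\cdot(\frn,V_n)$ in both even and odd degrees.

(c) For every knot there are an integer $n$, a weight $\mu$, and $\theta$-stable Borel subalgebras $\frh\oplus\frn$ and $\frh\oplus\frn'$ with the following property. The generalized $(\mu-\rho(\frn))$-weight space of $H^\cdot(\frn,V_n)$ is the Khovanov homology of the knot, while the generalized $(\mu-\rho(\frn'))$-weight space of $H^\cdot(\frn',V_n)$ is two-dimensional.
\end{cor}

\begin{proof}
(a) For $n=1$, the module $P$ is the big projective module of $\mathfrak{sl}(2,\C)$. The Casimir element does not act semisimply on it, and hence not on $H^1_{(\rho,-\rho)}(\caL(P,P))=\End P$. By the Casselman--Osborne theorem it acts there through $U(\frh)$. Now use Lemma \ref{wall}(a).

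(b) The Khovanov homology of the right-handed trefoil is nonzero in degrees $0$, $2$ and $3$.

(c) Write the knot as $\Lk(a,b)$ and put $\mu=(a,-b)$. Conjugating $\frn$ by an element of the Weyl group of $K$, with $\mu$ fixed, has the same effect as permuting the entries of $a$ and $b$ simultaneously, with $\frn$ fixed. Renumber the $2n$ points in the order in which the knot passes through them. The new diagram can be drawn without crossings, so it represents the unknot.
\end{proof}

\end{document}
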